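\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathscr A}
\newcommand{\HH}{\mathscr H}
\newcommand{\PP}{\mathscr P}
\newcommand{\LL}{\mathfrak L_\alpha}
\newcommand{\hL}{\widehat{\mathfrak L}_\alpha}
\newcommand{\hB}{\widehat B}
\newcommand{\hE}{\widehat E}
\newcommand{\Ho}{\mathrm H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{c_{\rm BPS}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cut}{\operatorname{Cut}}

\begin{document}

\title[Non-contractible orbits and the Ma\~n\'e critical value]{Non-contractible periodic orbits in twisted disc bundles and the Ma\~n\'e critical value}
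\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37J46; 53D35; 70H12}
\keywords{Twisted cotangent bundles, non-contractible periodic orbits, Biran--Polterovich--Salamon capacity, Ma\~n\'e critical value, stable displaceability}

\begin{abstract}
Gong proved that a compactly supported Hamiltonian on a twisted disc bundle over $M$, sufficiently negative on the zero section, has a $1$-periodic orbit in a given atoroidal class, provided that the magnetic form is small and has a primitive of at most linear growth on the universal cover. We remove the growth hypothesis, make the smallness condition depend only on $C^0$ data, and extend the result to every class with non-zero Novikov homology. If $\dim M\ne3$, the atoroidal classes are exactly those for which the original threshold works for all metrics.

We also treat arbitrary closed magnetic forms of any size. The Biran--Polterovich--Salamon capacity relative to the disc bundle of radius $\rho$ is finite in all larger disc bundles if and only if $\rho^2/2$ is at least the Ma\~n\'e critical value. Our bound for it is attained on hyperbolic surfaces. As an application, a sublevel set of the kinetic energy is stably displaceable if and only if its energy is below the critical value.
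\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

Throughout, $(M,g)$ is a closed connected Riemannian manifold and $\sigma$ is a closed $2$-form on $M$. We equip the cotangent bundle $\pi:T^*M\to M$ with the twisted symplectic form
$$\omega_\sigma=dq\wedge dp+\pi^*\sigma,$$
and define Hamiltonian vector fields by $\iota(X_{H,\sigma})\omega_\sigma=dH_t$. Put
$$D_R=\{|p|<R\},\qquad \bar D_\rho=\{|p|\le\rho\},\qquad \HH_R=C_c^\infty(S^1\times D_R),$$
where $S^1=\R/\Z$. The letter $\alpha$ denotes a free homotopy class of loops in $M$, and $l_\alpha$ is the least length of a loop in it. Let $\PP_\alpha(H,\sigma)$ be the set of $1$-periodic orbits of $X_{H,\sigma}$ whose projections represent $\alpha$. We always assume $\alpha\neq0$, since the trivial class contains the constant orbits outside the support of $H$.

For $\sigma=0$, every $H\in\HH_R$ with $\sup_{S^1\times M}H<-Rl_\alpha$ has an orbit in the class $\alpha$, and this threshold is sharp. This is due to Biran, Polterovich and Salamon \cite{BPS} for flat tori and negatively curved manifolds, and to Weber \cite{We} in general. See \cite{GX} for Finsler metrics and \cite{BK} for Liouville domains. Niche \cite{Ni} considered small magnetic forms in negative curvature. The main theorem of Gong \cite{Go} says that such an $H$ satisfies $\PP_\alpha(H,\delta\sigma)\ne\emptyset$ for $|\delta|<\delta_0(H,g,\sigma,\alpha)$, under two hypotheses:
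\begin{itemize}
\item the lift of $\sigma$ to the universal cover has a primitive of at most linear growth;
\item $\alpha$ is \emph{$\sigma$-atoroidal}, that is, $\sigma$ integrates to zero over every torus swept out by a circle of loops in the class $\alpha$.
\end{itemize}
Benedetti and Ritter \cite{BR} and Groman and Merry \cite{GM} later computed the symplectic cohomology of twisted cotangent bundles without growth conditions, for surfaces and in all dimensions respectively. These computations do not keep track of the action filtration. Groman and Merry ask whether their results on non-contractible orbits have a counterpart for the capacities of \cite{BPS}.

The purpose of this paper is to find out which of the hypotheses in Gong's theorem are needed, and what happens when the magnetic form is not small. We use no Floer theory. Existence of orbits comes from a linking argument for a finite-dimensional action functional, in the tradition of Chaperon \cite{Ch}, Hofer--Viterbo \cite{HV} and Gol\'e \cite{Gol}. Non-existence comes mainly from loops of diffeomorphisms of $M$.

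\subsection{Main results}

Let $\LL$ be the space of $W^{1,2}$ loops in the class $\alpha$. Write $L(\gamma)$ for the length of a loop and $\|\dot\gamma\|$ for the $L^2$ norm of its velocity. Let $\Gamma\subset\R$ be the group of integrals of $\sigma$ over the tori defined by loops in $\LL$. Thus $\alpha$ is $\sigma$-atoroidal if and only if $\Gamma=0$.

Fix a shortest geodesic $\gamma_\alpha\in\LL$. For a homotopy $w:[0,1]\times S^1\to M$ from $\gamma_\alpha$ to $\gamma$, put $\A(\gamma)=\int w^*\sigma$. This is a single-valued function on a covering $\hL\to\LL$ with deck group $\Gamma$. All homology is taken with coefficients in $\Z_2$. Then $\Ho_*(\hL)$ is a module over the integral domain $\Z_2[\Gamma]$.

\begin{definition}
Let $l_\alpha^\sigma\in[l_\alpha,\infty]$ be the infimum of all $\tau$ such that some cycle in $\{\|\dot\gamma\|<\tau\}\subset\hL$ represents a class in $\Ho_*(\hL)$ which is not $\Z_2[\Gamma]$-torsion.
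\end{definition}

If $\alpha$ is $\sigma$-atoroidal, the class of a point shows that $l^\sigma_\alpha=l_\alpha$. In general, $l_\alpha^\sigma$ is finite exactly when the Novikov homology of $\LL$ twisted by $\sigma$ is non-zero. This also happens for some classes which are not atoroidal; see Section~\ref{ss:novex}.

\begin{theorem}\label{thm:small}
Let $\sigma$ be any closed $2$-form, and suppose that $l^\sigma_\alpha<\infty$. Let $0<\rho<R$, $c>Rl_\alpha^\sigma-\rho l_\alpha$ and $A\ge0$. There is $\delta_0=\delta_0(g,\sigma,\alpha,R,\rho,c,A)>0$ with the following property. If $H\in\HH_R$ satisfies $H\le-c$ on $S^1\times\bar D_\rho$, and
$$\text{either }\ \sup H\le A\quad\text{or}\quad\inf H\ge-A,$$
then $\PP_\alpha(H,\delta\sigma)\neq\emptyset$ for all $|\delta|<\delta_0$.
\end{theorem}

Neither the condition $\rho>0$ nor the one-sided bound on $H$ can be dropped; see Section~\ref{ss:hyp}. The uniform estimates in \cite{Go} require both $H\le0$ and $H>-A$, as well as a fixed smaller support. Choosing $\rho$ small in terms of $H$, we obtain Gong's theorem with no growth condition and for more classes.

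\begin{corollary}\label{cor:small}
Let $\sigma$ be any closed $2$-form. If $H\in\HH_R$ satisfies $\sup_{S^1\times M}H<-Rl_\alpha^\sigma$, then $\PP_\alpha(H,\delta\sigma)\ne\emptyset$ for all sufficiently small $|\delta|$. In particular, this holds with threshold $Rl_\alpha$ for every $\sigma$-atoroidal class.
\end{corollary}

For the threshold $Rl_\alpha$, the atoroidal condition is also necessary.

\begin{theorem}\label{thm:converse}
Suppose that $\dim M\neq3$ and that $\alpha$ is not $\sigma$-atoroidal. Then there is a metric $g$ such that, for every $R>0$, some $H\in\HH_R$ with $\sup_{S^1\times M}H<-Rl_\alpha$ has $\PP_\alpha(H,\delta\sigma)=\emptyset$ for all sufficiently small $\delta\ne0$.
\end{theorem}

We now drop the smallness assumption, together with all global bounds on $H$. For $0\le\rho<R$, the \emph{Biran--Polterovich--Salamon capacity} $\cB(R,\rho;\sigma,\alpha)$ is the infimum of all $c>0$ such that every $H\in\HH_R$ with $H\le-c$ on $S^1\times\bar D_\rho$ has $\PP_\alpha(H,\sigma)\ne\emptyset$.

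Let $r_\sigma\in[0,\infty]$ be the least $r$ such that
\begin{equation}\label{e:iso}
\int_{\mathbb D}w^*\sigma\le r\,L(w|_{\partial\mathbb D})\qquad\text{for every smooth disc }w:\mathbb D\to M,
\end{equation}
with $r_\sigma=\infty$ if there is no such $r$. Then $r_\sigma^2/2$ is the \emph{Ma\~n\'e critical value} of the universal cover. It is finite exactly when the lift of $\sigma$ has a bounded primitive; see \cite[Section 2]{Me1}. Our proofs use only \eqref{e:iso}. Finally, set
$$S_r=rL-\A:\hL\to\R,\qquad m_\alpha(r)=\inf S_r .$$

\begin{theorem}\label{thm:mane}
Let $\sigma$ be any closed $2$-form, and let $\rho\ge0$.
\begin{enumerate}
\item If $\rho\ge r_\sigma$, then for every $\alpha\ne0$ and every $R>\rho$,
$$\cB(R,\rho;\sigma,\alpha)\le m_\alpha(R)-m_\alpha(\rho)\le(R-\rho+2r_\sigma)\,l_\alpha .$$
\item If $\rho<r_\sigma$, there is $R_0$ such that for every $c>0$ some $H\in\HH_{R_0}$ satisfies $H\le-c$ on $S^1\times\bar D_\rho$ and has only contractible $1$-periodic orbits. Hence $\cB(R,\rho;\sigma,\alpha)=\infty$ for all $R\ge R_0$ and all $\alpha\ne0$.
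\end{enumerate}
\end{theorem}

Since $r_{\delta\sigma}=|\delta|r_\sigma$, the range of $\delta$ in which the capacity is finite for all $R$ is exactly $|\delta|r_\sigma\le\rho$. The first inequality in (1) is an equality for $\sigma=0$, where it contains Weber's theorem. It is also an equality for hyperbolic surfaces with the area form; see Section~\ref{ss:sharp}. Special cases of (2) are Theorem C of \cite{BPS}, which corresponds to $\rho=0$ and exact forms on the torus, and Ginzburg's example on hyperbolic surfaces \cite{Gi}.

\subsection{Applications}

A compact set $X\subset T^*M$ is \emph{stably displaceable} if $X\times S^1$ can be moved off itself by a compactly supported Hamiltonian diffeomorphism of $T^*M\times T^*S^1$. Here $S^1$ is the zero section of $T^*S^1$.

\begin{corollary}\label{cor:displ}
For every closed $2$-form $\sigma$, the set $\bar D_\rho\subset(T^*M,\omega_\sigma)$ is stably displaceable if and only if $\rho<r_\sigma$. In particular, if $\sigma$ has no bounded primitive on the universal cover, every compact set is stably displaceable.
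\end{corollary}

Cieliebak, Frauenfelder and Paternain \cite{CFP} proposed, as one of their paradigms, that energy levels below the critical value are displaceable when $\chi(M)=0$. Corollary~\ref{cor:displ} proves the stabilized form of this statement for the kinetic energy on every closed manifold. To our knowledge this was previously known only for small energies \cite{LS,Po,Sc} and in special geometries \cite{BP,CFP}. Stable non-displaceability above the critical value is due to Merry \cite{Me2}; we include a short proof.

\begin{corollary}[Almost existence]\label{cor:ae}
\leavevmode
\begin{enumerate}
\item Let $K:T^*M\to\R$ be smooth, proper and bounded below, and suppose that $r_\sigma<\infty$. For every $\alpha\ne0$ and almost every $s>\max_{\bar D_{r_\sigma}}K$, the level $\{K=s\}$ carries a closed orbit in the class $\alpha$.
\item If $l_\alpha^\sigma<\infty$, there is $r_0$ such that, for almost every $r>r_0$, the twisted geodesic flow has a closed orbit in the class $\alpha$ on $\{|p|=r\}$.
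\end{enumerate}
\end{corollary}

No convexity is assumed in (1). For $K=|p|^2/2$, every supercritical level carries such an orbit by \cite{Me1}. Part (2) removes the growth condition and the upper bound on the energy from the corresponding result of \cite{Go}.

\begin{remark}
Some questions remain open. We do not know whether Theorem~\ref{thm:converse} holds in dimension three, except when the torus in its proof can be embedded. When $l_\alpha^\sigma=\infty$, we do not decide whether some larger finite threshold works in Corollary~\ref{cor:small}. We also do not determine the least $R_0$ in Theorem~\ref{thm:mane}(2), or prove displaceability without stabilization.
\end{remark}

Section~\ref{sec:2} introduces the discrete action functional. In Section~\ref{sec:3} we prove Theorem~\ref{thm:key}, from which all our existence results follow. Section~\ref{sec:4} constructs Hamiltonian loops below the critical value. Section~\ref{sec:5} contains the proofs of the results above and some examples.

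\section{The discrete action functional}\label{sec:2}

\subsection{Preliminaries}

We identify $TM$ with $T^*M$ and use the Levi-Civita splitting of $TT^*M$. Hamilton's equations read
\begin{equation}\label{e:ham}
\dot q=\nabla_pH,\qquad \nabla_tp=-\nabla_qH+\sigma(\dot q,\cdot).
\end{equation}
Fix $\eps_0>0$ smaller than the injectivity radius. For a large integer $N$, let $B=B_N$ be the set of $q=(q_i)_{i\in\Z/N}\in M^N$ such that $d(q_i,q_{i+1})<\eps_0$ for all $i$ and the geodesic polygon $P_q$, with $P_q(i/N)=q_i$, lies in $\LL$. This is an open subset of $M^N$. Put $v_i=\exp_{q_i}^{-1}q_{i+1}$.

Let $E\to B$ be the vector bundle with fibre $\bigoplus_iT^*_{q_i}M$. Let $\hB$ and $\hE$ be the coverings of $B$ and $E$ induced from $\hL$ by $q\mapsto P_q$. We regard $\hB$ as a subset of $\hL$. Given $H\in\HH_R$, write $H_i=H(i/N,\cdot)$ and define on $\hE$
$$G(q,p)=\sum_i\langle p_i,v_i\rangle-\A(P_q),\qquad F(q,p)=G(q,p)-\frac1N\sum_iH_i(q_i,p_i).$$
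The differentials $dG$ and $dF$ descend to $E$. Note that $G$ is the function $F$ for $H=0$.

We give $\R^N$ the norm $\|\mu\|^2=\frac1N\sum\mu_i^2$, and likewise put $\|p\|^2=\frac1N\sum|p_i|^2$. Define $k=(k_i):E\to\R^N$ by $k_i=\sqrt{1+|p_i|^2}$, so that $\|k\|^2=1+\|p\|^2$. In this section, $C$ and $O(\cdot)$ involve constants independent of $N$.

\subsection{Almost critical points}

For $V>0$, call a point of $E$ \emph{$V$-critical} for $F$ if at this point
$$dF=\frac1N\sum_i\mu_i\,dk_i\qquad\text{for some }\mu\in\R^N\text{ with }\|\mu\|\le V.$$
Let $p_i'$ and $v_i'$ be the parallel transports of $p_{i-1}$ and $v_{i-1}$ to $q_i$ along $P_q$, and put $\beta_i=|v_{i-1}|+|v_i|$. At a $V$-critical point,
\begin{align}
v_i&=\frac1N\Big(\nabla_pH_i+\mu_i\frac{p_i}{k_i}\Big),\label{e:d1}\\
p_i-p_i'&=-\frac1N\nabla_qH_i+\frac12\sigma(v_i'+v_i,\cdot)+O\big((k_{i-1}+k_i)\beta_i^2\big).\label{e:d2}
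\end{align}
Equation \eqref{e:d1} is obtained by varying $p_i$. For \eqref{e:d2}, move $q_i$ with unit velocity $\xi$ and keep $p_i$ parallel, so that $k$ is unchanged. By the Jacobi equation, up to errors $O(\beta_i^2)$, the derivative of $v_i$ is $-\xi$, that of $v_{i-1}$ is the parallel transport of $\xi$, and that of $\A$ is $\frac12\sigma(\xi,v_i'+v_i)$.

\begin{lemma}\label{lem:crit}
\leavevmode
\begin{enumerate}
\item At every $V$-critical point of $G$,
$$\max_ik_i-\min_ik_i\le\frac{CV^2}{N}\max_ik_i .$$
\item If $\PP_\alpha(H,\sigma)=\emptyset$, there is $V>0$ such that $F$ has no $V$-critical points for all large $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{e:d1}, $\sum\beta_i^2\le4V^2/N$, and $v_i$, $v'_i$ are multiples of $p_i$, $p_i'$ respectively. Hence
$$\sigma(v_i'+v_i,\,p_i+p_i')=\sigma(v_i'-v_i,\,p_i-p_i').$$
By \eqref{e:d2}, $|p_i-p_i'|\le C(k_{i-1}+k_i)\beta_i$. Pairing \eqref{e:d2} with $p_i+p_i'$ therefore gives
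$$|k_i^2-k_{i-1}^2|\le C(k_{i-1}+k_i)^2\beta_i^2 .$$
Divide by $k_{i-1}+k_i$ and sum over $i$.

(2) Suppose that there are $V_N$-critical points along a sequence $N\to\infty$, with $V_N\to0$. By \eqref{e:d1}, $|v_i|\le(C+|\mu_i|)/N$. Thus $\sum\beta_i\le C$ and $\sum\beta_i^2\le C/N$.

If $|p_i|\ge R$ for all $i$, then $l_\alpha\le\sum|v_i|\le V_N$, which is impossible for large $N$. So $\min|p_i|<R$. Summing \eqref{e:d2} gives $\max k_i\le C+(C/N)\max k_i$. Hence all points $(q_i,p_i)$ lie in a fixed compact set.

Interpolate the $p_i$ linearly in parallel frames along $P_q$. This gives loops $x^N$ in $T^*M$. By \eqref{e:d1} and \eqref{e:d2}, they are bounded in $W^{1,2}$ and solve \eqref{e:ham} up to an error of $L^1$ norm $O(V_N+1/N)$. A subsequence converges uniformly to an element of $\PP_\alpha(H,\sigma)$, a contradiction.
\end{proof}

\subsection{Descending vector fields}

\begin{lemma}\label{lem:field}
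Fix $H$ and $V>0$, and let $N$ be large. On any open set $\mathcal U\subset E$ without $V$-critical points of $F$, there is a smooth vector field $X$ such that
$$dF(X)=-1,\qquad\|dk(X)\|<1/V,$$
and such that its integral curves stay in compact subsets of $E$ over bounded time intervals.
\end{lemma}

\begin{proof}
Suppose that $|dF(X)|\le V\|dk(X)\|$ for all tangent vectors $X$ at some point. Then $dF$ factors through $dk$ by a functional of norm at most $V$, so the point is $V$-critical. Hence at every point of $\mathcal U$ some vector satisfies the two displayed conditions.

If $|v_i|\ge\eps_0/2$ for some $i$, this vector can be chosen tangent to the fibre of $E$. Indeed, moving $p_i$ with unit speed in the direction $-v_i$ gives $dF\le-\eps_0/2+C/N$ and $\|dk\|\le N^{-1/2}$, and it remains to rescale.

The conditions are convex. So a partition of unity gives a vector field $X$ which satisfies them and is tangent to the fibres wherever $\max|v_i|\ge\eps_0/2$. Along an integral curve, $\max|v_i|$ never exceeds the larger of $\eps_0/2$ and its initial value. Thus $q$ stays in a compact subset of $B$, while $\|k\|$ grows at most linearly.
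\end{proof}

\section{Deformations of sublevel sets}\label{sec:3}

\subsection{Two deformations}

\begin{proposition}\label{prop:acyclic}
If $\PP_\alpha(H,\sigma)=\emptyset$ and $N$ is large, then $\Ho_*(\hE,\{F<a\})=0$ for all $a\in\R$. In particular, $\Ho_*(\hE,\{G<a\})=0$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:crit}(2) and~\ref{lem:field} give a complete vector field on $E$ with $dF(X)=-1$. Its lifted flow preserves $\{F<a\}$ and moves every compact set into it. The last statement is the case $H=0$.
\end{proof}

The next proposition is where we use the support of $H$. It allows us to replace $F$ by $G$ on a sphere bundle, although $H$ need not vanish at the individual points $(q_i,p_i)$.

\begin{proposition}\label{prop:sphere}
Let $H\in\HH_R$, $R'>R$ and $\eps>0$. For large $N$, there is a homotopy $h_s:\{\|p\|=R'\}\to\hE$, $s\in[0,1]$, starting at the inclusion, such that
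\begin{enumerate}
\item $\|p\|>R$ throughout the homotopy;
\item $G\circ h_s\le G$ for all $s$;
\item $F\circ h_1\le G+\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $A=\max|H|$, $\kappa=\sqrt{1+R^2}$, $\kappa'=\sqrt{1+R'^2}$ and
$$e=\|k-(\kappa',\dots,\kappa')\|.$$
The proportion of indices with $|p_i|<R$ is at most $e^2/(\kappa'-\kappa)^2$. Therefore
\begin{equation}\label{e:FG}
F\le G+A\min\{1,\ e^2/(\kappa'-\kappa)^2\}.
\end{equation}
Choose $\eta\in(0,\kappa'-\kappa)$ with $36A\eta^2\le\eps(\kappa'-\kappa)^2$. Set $V=(A+1)/\eta$ and
$$\mathcal U=\big\{\,\big|\|k\|-\kappa'\big|<\eta,\ e>2\eta\,\big\}.$$
At a $V$-critical point of $G$ with $|\|k\|-\kappa'|<\eta$, Lemma~\ref{lem:crit}(1) gives $k_i=\|k\|+O(1/N)$ for all $i$. So for large $N$ there is no such point in $\mathcal U$.

Let $X$ be the vector field given by Lemma~\ref{lem:field} for $G$ on $\mathcal U$. In time $A$, its flow moves $k$ by at most $A/V<\eta$. Hence a point with $\|k\|=\kappa'$ and $e>3\eta$ stays in $\mathcal U$ up to time $A$.

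Choose a continuous function $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,4\eta]$ and $\theta=1$ on $[5\eta,\infty)$. Let $h_s(x)$ be obtained by flowing $x$ for the time $sA\theta(e(x))$. Then (2) is clear, and (1) holds because $\|k\|>\kappa'-\eta>\kappa$. If $e(x)\ge5\eta$, then $G$ drops by $A$. Otherwise $e(h_1(x))<6\eta$. In both cases \eqref{e:FG} gives (3).
\end{proof}

\subsection{Hamiltonians without orbits in the class \texorpdfstring{$\alpha$}{alpha}}

Define $\widetilde S_R(\gamma)=R\|\dot\gamma\|-\A(\gamma)$ on $\hL$. Then $\widetilde S_R\ge S_R$, with equality on loops of constant speed.

\begin{theorem}\label{thm:key}
Let $\sigma$ be any closed $2$-form, $0\le\rho<R$ and $c\ge0$. Suppose that $H\in\HH_R$ satisfies $H\le-c$ on $S^1\times\bar D_\rho$, and that $\PP_\alpha(H,\sigma)=\emptyset$. Put
$$\Delta=\min\{\sup H,\ -\inf H-c\}\ge0 .$$
Then, for every $a\in\R$, inclusion induces the zero map
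$$\Ho_*\big(\{\widetilde S_R<a\}\big)\longrightarrow\Ho_*\big(\{S_\rho<a+\Delta\},\ \{S_\rho<a-c\}\big).$$
\end{theorem}

\begin{proof}
\textbf{Step 1. Passing to polygons.} Let $z$ be a cycle in $\{\widetilde S_R<a\}$. Choose $R'>R$ and $\eps>0$ such that $\widetilde S_{R'}<a-4\eps$ on its support. Take $N$ so large that Propositions~\ref{prop:acyclic} and~\ref{prop:sphere} apply.

Consider the usual homotopy which gradually replaces each arc $\gamma|_{[i/N,(i+1)/N]}$ by a minimal geodesic. It does not increase $\|\dot\gamma\|$, and it changes $\A$ by $O(1/N)$ on the support of $z$. So for large $N$ we may assume that $z$ lies in
$$U_0=\hB\cap\{\widetilde S_{R'}<a-3\eps\}.$$
Put $U=\hB\cap\{S_\rho<a+\Delta\}$ and $U'=\hB\cap\{S_\rho<a-c\}$. It suffices to show that $\Ho_*(U_0)\to\Ho_*(U,U')$ vanishes.

\textbf{Step 2. A disc bundle and a section.} Let $Q$ be the disc bundle $\{\|p\|\le R'\}$ over $U_0$, and let $\partial Q$ be its sphere bundle. By the Cauchy--Schwarz inequality, $\sum\langle p_i,v_i\rangle\le\|p\|\,\|\dot P_q\|$. Hence
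\begin{equation}\label{e:Q}
G<a-3\eps\quad\text{on }Q.
\end{equation}
Let $Z\subset\hE$ be the image of the section $p_i=\rho v_i/\sqrt{|v_i|^2+\eps_1^2}$, where $\eps_1>0$ and $N\rho\eps_1\le\eps$. On $Z$ we have $|p_i|\le\rho$ and $\langle p_i,v_i\rangle\ge\rho(|v_i|-\eps_1)$. Hence
\begin{equation}\label{e:Z}
G\ge S_\rho-\eps\quad\text{and}\quad F\ge S_\rho+c-\eps\qquad\text{on }Z.
\end{equation}
Put $Y=\hE|_U\cup(\hE\setminus Z)$ and $Y'=\hE|_{U'}\cup(\hE\setminus Z)$. Over $U_0$, the section $Z$ lies in the interior of $Q$. By excision and the Thom isomorphism, the map $\Ho_*(U_0)\to\Ho_*(U,U')$ is identified, up to a shift of degree, with
\begin{equation}\label{e:thom}
\Ho_*(Q,\partial Q)\longrightarrow\Ho_*(Y,Y').
\end{equation}

\textbf{Step 3. Factoring through an acyclic pair.} Let $a'=a-2\eps$ and $W'=\{F<a'\}$. Let
$$W=\{G<a'+\sup H\}\qquad\text{or}\qquad W=\{F<a'-\inf H\},$$
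according as the first or the second term realizes the minimum defining $\Delta$. In both cases $W$ contains $W'$ and $\{G<a'\}$. By \eqref{e:Z}, $(W,W')\subset(Y,Y')$. By Proposition~\ref{prop:acyclic} and the exact sequence of the triple $(\hE,W,W')$,
$$\Ho_*(W,W')=0.$$

Take a relative cycle in $(Q,\partial Q)$, and add to it the chain swept out by its boundary under the homotopy of Proposition~\ref{prop:sphere}. By (1) of that proposition, the added chain avoids $Z$. So the class in $\Ho_*(Y,Y')$ is unchanged. By (2), (3) and \eqref{e:Q}, the new chain is a relative cycle in $(W,W')$. Thus \eqref{e:thom} vanishes.
\end{proof}

\section{Hamiltonian loops below the critical value}\label{sec:4}

The use of contractible Hamiltonian loops to exclude non-contractible orbits goes back to \cite{BPS}. Lifts of contractible loops of diffeomorphisms are used for a related purpose in contact topology in \cite{Ul}. The main point here is Lemma~\ref{lem:diffeo}, which turns a single loop violating \eqref{e:iso} into a loop of diffeomorphisms all of whose orbits violate it.

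\subsection{Loops of diffeomorphisms}

Fix $\rho\ge0$. A \emph{capped loop} is a smooth map $f:[0,1]\times S^1\to\Diff(M)$ with $f_{0,t}=\mathrm{id}$. It is \emph{based} if also $f_{s,t}=\mathrm{id}$ for all $t$ near $0$. Put
$$b_f(t,q)=\rho\,|\partial_tf_{1,t}(q)|-\int_0^1\sigma\big(\partial_sf_{s,t}(q),\partial_tf_{s,t}(q)\big)\,ds,\qquad\ell_f(q)=\int_0^1b_f(t,q)\,dt .$$
Thus $\ell_f(q)$ is $\rho$ times the length of the orbit of $q$, minus the $\sigma$-area of its cap. The function $\ell_f$ is continuous, and it is additive under concatenation of based capped loops in the variable $t$.

\begin{lemma}\label{lem:diffeo}
If $\rho<r_\sigma$, there is a capped loop $f$ with $\ell_f<0$ on all of $M$.
\end{lemma}

\begin{proof}
\textbf{Step 1. One point.} Take a disc violating \eqref{e:iso} for $r=\rho$. Reparametrize it as a map $w:[0,1]\times S^1\to M$ which equals a point $q_*$ for $s=0$ and for $t$ near $0$. Extend $\partial_sw(s,t)$ to a smooth family of vector fields on $M$, vanishing for $t$ near $0$, and integrate in $s$. This gives a based capped loop $f$ with $f_{s,t}(q_*)=w(s,t)$. So $\ell:=\ell_f$ is negative at $q_*$.

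\textbf{Step 2. Averaging.} We claim that some convex combination of the functions $\ell\circ h$, with $h\in\Diff_0(M)$, is negative everywhere. Otherwise the Hahn--Banach theorem separates their convex hull from the open cone of negative functions in $C(M)$. This gives a probability measure $\mu$ on $M$ with
\begin{equation}\label{e:HB}
\int\ell\circ h\,d\mu\ge0\qquad\text{for all }h\in\Diff_0(M).
\end{equation}
The relation $y\in\Cut(x)$ is closed and symmetric, and every cut locus has volume zero. By Fubini's theorem, $\mu(\Cut(x))=0$ for almost every $x$ with respect to volume. Choose such an $x$ with $\ell(x)<0$.

The map $\exp_x$ identifies $M\setminus\Cut(x)$ with a star-shaped open set. So the flow of a cut-off radial vector field moves any compact subset of $M\setminus\Cut(x)$ arbitrarily close to $x$. Hence the integral in \eqref{e:HB} can be made arbitrarily close to $\ell(x)<0$. This proves the claim. We may take the coefficients to be rational, so that $\sum_in_i\,\ell\circ h^i<0$ for some positive integers $n_i$ and some $h^i\in\Diff_0(M)$.

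\textbf{Step 3. Conjugation.} Let $h_u$, $u\in[0,1]$, be an isotopy from the identity to $h$, and let $n\ge1$. Let $\theta:[0,1]\to[0,1]$ be nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. Concatenate in $t$ the families
$$h_{s\theta(t)},\qquad f_{s,t}\circ h_s\ \ (n\text{ times}),\qquad h_{s\theta(1-t)} .$$
The result is a based capped loop $f'$. The first and last pieces sweep out no area. By Stokes' theorem, the caps $f_{s,t}(h_s(q))$ and $f_{s,t}(h(q))$ have the same area. Hence
$$\ell_{f'}\le n\,\ell\circ h+C_h,$$
where $C_h$ depends on the isotopy but not on $n$.

Apply this with $h=h^i$ and $n=jn_i$, and concatenate over $i$. The resulting function is at most $j\sum_in_i\,\ell\circ h^i+\sum_iC_{h^i}$, which is negative for large $j$.
\end{proof}

\subsection{Lifting to the twisted cotangent bundle}

Let $K_{s,t}$, $(s,t)\in[0,1]\times S^1$, be a smooth family of functions on $T^*M$. For fixed $t$, let $s\mapsto\phi_{s,t}$ be its Hamiltonian flow with $\phi_{0,t}=\mathrm{id}$, which we assume to exist. Define $H$ by
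\begin{equation}\label{e:H}
H_t\circ\phi_{1,t}=\int_0^1(\partial_tK_{s,t})\circ\phi_{s,t}\,ds .
\end{equation}
The variation of constants formula gives $\partial_t\phi_{1,t}=X_{H,\sigma}\circ\phi_{1,t}$. So the trajectories of $H$ are the curves $t\mapsto\phi_{1,t}(x)$. All of them are $1$-periodic and contractible.

\begin{proposition}\label{prop:loop}
Suppose that a capped loop $f$ has $\ell_f<0$ everywhere. Then there is a compactly supported family $K$ for which the function $H$ in \eqref{e:H} is compactly supported and negative on $S^1\times\bar D_\rho$.
\end{proposition}

\begin{proof}
Choose a smooth function $b\ge b_f$ on $S^1\times M$ whose time average $\bar b(q)$ is negative for all $q$. The function $U_t(q)=\int_0^t(\bar b(q)-b(t',q))\,dt'$ is $1$-periodic in $t$. Put
$$Y_{s,t}=\partial_sf_{s,t}\circ f_{s,t}^{-1},\qquad u_{s,t}=U_t\circ f_{s,t}^{-1},\qquad K_{s,t}=\langle p,Y_{s,t}(q)\rangle+u_{s,t}(q).$$
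In local coordinates, the flow of $K$ is given by
$$\partial_sq=Y,\qquad\partial_sp=-\langle p,DY\,\cdot\,\rangle-du+\sigma(Y,\cdot).$$
It covers $f_{s,t}$ and is affine in $p$, so it exists for all $s\in[0,1]$.

Write $(q,p)=\phi_{s,t}(q_0,p_0)$. Since $\partial_s\partial_tq=\partial_tY+DY\,\partial_tq$, we have
$$\partial_s\langle p,\partial_tq\rangle=\langle p,\partial_tY\rangle-du(\partial_tq)+\sigma(\partial_sq,\partial_tq).$$
Differentiating $u_{s,t}(q)=U_t(q_0)$ in $t$ gives $\partial_tu+du(\partial_tq)=\partial_tU_t(q_0)$. Therefore
$$(\partial_tK)(q,p)=\partial_s\langle p,\partial_tq\rangle-\sigma(\partial_sq,\partial_tq)+\partial_tU_t(q_0).$$
Integrate in $s$, noting that $\partial_tq=0$ at $s=0$. If $\phi_{1,t}(q_0,p_0)\in\bar D_\rho$, we obtain
$$H_t\big(\phi_{1,t}(q_0,p_0)\big)\le b_f(t,q_0)+\partial_tU_t(q_0)\le\bar b(q_0)<0 .$$

Finally, multiply $K$ by a compactly supported function of $|p|$ which equals $1$ near the compact set $\bigcup_{s,t}\phi_{s,t}\phi_{1,t}^{-1}(\bar D_\rho)$. By \eqref{e:H}, this does not change $H$ on $\bar D_\rho$, and it makes $H$ compactly supported.
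\end{proof}

\section{Proofs of the main theorems and remarks}\label{sec:5}

\subsection{Proof of Theorem~\ref{thm:small}}

The following lemma is a version of a familiar fact from Novikov theory: classes which can be moved to infinity are torsion. Compare \cite{Fa}.

\begin{lemma}\label{lem:nov}
Let $\zeta\in\Ho_j(\hL)$ be non-torsion, and let $L_1>0$. There is $C_1>0$ such that no cycle in $\{L<L_1,\ \A>C_1\}$ represents $\zeta$.
\end{lemma}

\begin{proof}
Write the elements of $\Z_2[\Gamma]$ as sums of monomials $T^a$, where $T^a$ raises $\A$ by $a$. The least exponent defines a valuation $\operatorname{val}$ on the fraction field $\mathbb F$. Since $\zeta$ is non-torsion, there is a $\Z_2[\Gamma]$-linear map $y:\Ho_j(\hL)\to\mathbb F$ with $y(\zeta)=1$.

Fix $N>2L_1/\eps_0$. Dividing a loop into $N$ arcs of equal length defines a continuous map from $\{L<L_1\}\subset\LL$ into a compact subset of $B_N$. This subset lies in a finite subcomplex $X$ of a triangulation of $B_N$. By reparametrizing and then straightening the arcs, the map is homotopic to the inclusion in the space of continuous loops, which is homotopy equivalent to $\LL$. The lifted map changes $\A$ by a bounded amount. Thus a cycle in $\{L<L_1,\ \A>C_1\}$ representing $\zeta$ yields a simplicial cycle $z'$ in $\widehat X\cap\{\A>C_1-C'\}$ representing $\zeta$. Here $C'$ is independent of $C_1$.

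The map $y$, viewed on the simplicial cycles of $\widehat X$, extends linearly to all simplicial chains, as one sees by tensoring with $\mathbb F$. There are finitely many simplices up to the action of $\Gamma$. So there is $C''$ with $\operatorname{val}y(\Theta)\ge\min_\Theta\A-C''$ for every simplex $\Theta$. Hence $0=\operatorname{val}y(z')\ge C_1-C'-C''$, which is false for large $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
It suffices to treat $\delta>0$. Indeed, $l_\alpha^{-\sigma}=l_\alpha^\sigma$, and the case $\delta=0$ follows by the Arzel\`a--Ascoli theorem.

Choose $\tau>l_\alpha^\sigma$ with $R\tau<c+\rho l_\alpha$. Choose a cycle $z$ in $\{\|\dot\gamma\|<\tau\}$ representing a non-torsion class, and let $C_0$ be the maximum of $|\A|$ on its support. Choose $L_1$ with $\rho L_1>R\tau+A$, and let $C_1$ be given by Lemma~\ref{lem:nov}. Define $\delta_0$ by
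$$\delta_0(C_0+C_1)=\min\{\rho L_1-R\tau-A,\ c+\rho l_\alpha-R\tau\}.$$

Let $0<\delta<\delta_0$, and suppose that $\PP_\alpha(H,\delta\sigma)=\emptyset$. Apply Theorem~\ref{thm:key} to $\delta\sigma$, with $a=R\tau+\delta C_0$. Since $\Delta\le A$, the cycle $z$ vanishes in the homology of the pair
$$\big(\{\rho L-\delta\A<a+A\},\ \{\rho L-\delta\A<a-c\}\big).$$
Put $X_1=\{L<L_1\}$ and $X_2=\{\A>C_1\}$. By the choice of $\delta_0$, and since $L\ge l_\alpha$, this pair is contained in $(X_1\cup X_2,X_2)$. Also $z$ lies in $X_1$, because $L_1>\tau$. By excision, $z$ vanishes in $\Ho_*(X_1,X_1\cap X_2)$. So it is homologous to a cycle in $X_1\cap X_2$, contrary to Lemma~\ref{lem:nov}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:converse}}

We shall find a metric with the following property.
\begin{itemize}
\item[$(*)$] There is $\eps>0$ such that, for $0<|\delta|<\eps$, the $1$-form $dL-\delta\,d\A$ has no zero among the constant speed loops in $\LL$ of length less than $l_\alpha+\eps$.
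\end{itemize}
This suffices. Take $H=h(|p|)$, where $h$ is a constant less than $-Rl_\alpha$ near $0$, vanishes near $[R,\infty)$, and satisfies $0\le h'<l_\alpha+\eps$. An orbit in $\PP_\alpha(H,\delta\sigma)$ lies on a level $|p|=r$, with $r$ bounded away from zero. Its projection has constant speed $h'(r)$ and is a zero of $r\,dL-\delta\,d\A$. For small $\delta\ne0$ this contradicts $(*)$.

If $(*)$ fails for a metric $g$, there are loops $\gamma_j$ and non-zero numbers $\delta_j\to0$ such that $L(\gamma_j)\to l_\alpha$ and
\begin{equation}\label{e:test}
\frac12\int_0^1(\mathcal L_\xi g)(\dot\gamma_j,\dot\gamma_j)=\delta_jL(\gamma_j)\int_0^1\sigma(\xi,\dot\gamma_j)
\end{equation}
for all vector fields $\xi$ along and near $\gamma_j$. These loops solve the magnetic geodesic equation. So we may assume that they converge smoothly to a shortest geodesic in the class $\alpha$.

\textbf{Step 1. A torus.} Choose $f:\T^2\to M$ with $[f(s,\cdot)]=\alpha$ and $\int f^*\sigma\ne0$. We call the circles $\{s\}\times S^1$, and their images, \emph{leaves}. We may assume that
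$$\varphi(s):=\int_0^1\sigma(\partial_sf,\partial_tf)\,dt\neq0\qquad\text{for all }s.$$
To see this, write $f^*\sigma=b\,ds\wedge dt$ and replace $f(s,t)$ by $f(s+n\sin2\pi t,t)$. Then $\varphi(s)=\int_0^1b(s+n\sin2\pi t,t)\,dt$. As $n\to\infty$, this tends uniformly to $\int f^*\sigma$, by Fourier expansion of $b$ in $s$ and the Riemann--Lebesgue lemma.

If $\dim M=2$, then $f$ has non-zero degree and $M$ is not simply connected, so $M=\T^2$. Choose coordinates in which $\alpha$ is a multiple of the $t$-circle, and change them by the shear above. Take $g=ds^2+dt^2$. For the Killing field $\xi=\partial_s$, the left side of \eqref{e:test} vanishes. The integral on the right tends to a non-zero multiple of some $\varphi(s_0)$. This contradiction proves $(*)$. From now on, let $\dim M\ge4$.

\textbf{Step 2. A metric whose shortest loops are the leaves.} After a $C^1$-small perturbation, $f$ is an immersion whose only self-intersections are finitely many transverse double points. There are none if $\dim M\ge5$. We may assume that their preimages have distinct $s$-coordinates. Give $\T^2$ the metric $\Lambda^2ds^2+dt^2$, with $\Lambda>1$ so large that these preimages are at mutual distance greater than $1$.

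A loop in $X=f(\T^2)$ which has length at most $1$ and is non-contractible in $M$ must be a leaf. This is clear if it lifts to a loop in $\T^2$. Otherwise it meets exactly one double point, and each excursion from this point lifts to a loop of length less than $1$. The loop then lies in a wedge of two discs, and so is contractible.

Let $\nu\to\T^2$ be the normal bundle, with fibre coordinate $y$. Give it a Euclidean structure and a compatible connection $\nabla$ which is trivial near the preimages of the double points. Choose a function $\chi\ge0$ on $\T^2$ which vanishes near these points but does not vanish identically on any leaf. On the total space of $\nu$, put
$$g_\nu=\Lambda^2ds^2+(1+\chi|y|^2)\,dt^2+|\nabla y|^2 .$$
Near each double point, choose coordinates in $\R^2\times\R^2$ in which the two sheets are the two factors, parametrized isometrically. Extend $f$ to an immersion of a small disc bundle in $\nu$ which is given by these product coordinates near the double points and is injective elsewhere. Since $g_\nu$ is Euclidean near the double points, there is a metric $g_0$ on $M$ which pulls back to $g_\nu$ near the zero section.

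Let $\psi\ge0$ be a smooth function on $M$ which vanishes exactly on $X$, and to infinite order there. Put $g=(1+\Lambda'\psi)g_0$. The leaves have length $1$. As $\Lambda'\to\infty$, shortest $g$-loops in the class $\alpha$, parametrized with constant $g_0$-speed, subconverge uniformly to loops in $X$ of length at most $1$, that is, to leaves. So for large $\Lambda'$, every shortest loop lifts to a loop in $\nu$ winding once in the $t$-direction. Such a loop has length at least $1$. Equality forces $s$ to be constant, $\nabla y=0$ and $\chi y=0$, and hence $y=0$. Fix such a $\Lambda'$. Then all shortest loops in the class $\alpha$ are leaves.

\textbf{Step 3. The leaves do not survive.} Suppose that $(*)$ fails. The loops $\gamma_j$ converge to a leaf $\{s_0\}\times S^1$, so they lift to $\nu$. There $g$ agrees with $g_\nu$ to infinite order along the zero section. Put $n_j=\max|y|+\|\nabla_ty\|_{L^2}$ along $\gamma_j$; then $n_j\to0$.

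First let $\xi$ be the fibrewise radial field. Then
$$\tfrac12\mathcal L_\xi g_\nu=\chi|y|^2dt^2+|\nabla y|^2 .$$
Since $\chi$ is positive somewhere on the limit leaf, the left side of \eqref{e:test} is at least $n_j^2/C$ for large $j$. The right side is $O(|\delta_j|n_j)$. Hence $n_j=O(|\delta_j|)$.

Now let $\xi$ be the horizontal lift of $\partial_s$, and let $\Omega$ be the curvature of $\nabla$. Then
$$\mathcal L_\xi g_\nu=(\partial_s\chi)|y|^2dt^2+2\langle\Omega(\partial_s,\cdot)y,\nabla y\rangle .$$
So the left side of \eqref{e:test} is $O(n_j^2)=O(\delta_j^2)$. The right side is $\delta_j(\pm\varphi(s_0)+o(1))$. As $\varphi(s_0)\ne0$, this is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:mane}}

(1) Let $w$ be a smooth homotopy from $\gamma_\alpha$ to $\gamma$. Apply \eqref{e:iso} to the map $(s,t)\mapsto w(s,jt)$ on the square $[0,1]^2$. This gives
$$j\A(\gamma)\le r_\sigma\big(jL(\gamma)+jl_\alpha+2L(w(\cdot,0))\big).$$
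Letting $j\to\infty$, we find $\A\le r_\sigma(L+l_\alpha)$ on $\hL$. Hence $m_\alpha(\rho)\ge(\rho-2r_\sigma)l_\alpha$. Also $m_\alpha(R)\le S_R(\gamma_\alpha)=Rl_\alpha$. This proves the second inequality.

Suppose that $H\in\HH_R$ satisfies $H\le-c$ on $S^1\times\bar D_\rho$ and $\PP_\alpha(H,\sigma)=\emptyset$. Let $a>m_\alpha(R)$. Reparametrization shows that $\{\widetilde S_R<a\}$ is not empty. By Theorem~\ref{thm:key} in degree zero, $\{S_\rho<a-c\}$ is not empty either. Thus $m_\alpha(\rho)<a-c$. Letting $a$ decrease to $m_\alpha(R)$ gives $c\le m_\alpha(R)-m_\alpha(\rho)$.

(2) Let $H\in\HH_{R_0}$ be given by Lemma~\ref{lem:diffeo} and Proposition~\ref{prop:loop}. For an integer $j\ge1$, the function $jH(jt,x)$ also lies in $\HH_{R_0}$. Its trajectories are the $j$-fold iterates of those of $H$, so they are $1$-periodic and contractible. For large $j$ it is at most $-c$ on $S^1\times\bar D_\rho$. \qed

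\subsection{Proofs of Corollaries~\ref{cor:displ} and~\ref{cor:ae}}

\begin{proof}[Proof of Corollary~\ref{cor:displ}]
Let $\rho<r_\sigma$, and take $K$ and $H$ from Proposition~\ref{prop:loop}. We use the standard suspension construction. Regard $K_{s,t}(x)$ as a Hamiltonian with time $s$ on $T^*M\times T^*S^1$, with coordinates $(x,t,r)$. By \eqref{e:H}, its time-one map is
$$(x,t,r)\longmapsto\big(\phi_{1,t}(x),\ t,\ r-H_t(\phi_{1,t}(x))\big).$$
Since $H<0$ on $S^1\times\bar D_\rho$, this map displaces $\bar D_\rho\times S^1\times\{0\}$. A cut-off in $r$ makes the support compact.

For the converse we adapt the displacement argument of \cite{BPS}. Suppose that $\rho\ge r_\sigma$, and that the flow $\psi_t$ of a compactly supported Hamiltonian $K_t$ displaces a neighbourhood $\mathcal O$ of $\bar D_\rho\times S^1$ at time one. We may assume that $K_t=0$ for $t$ near $0$ and $1$.

Give $M\times S^1$ the metric $g+\eps^2dt^2$ and the pull-back $\sigma'$ of $\sigma$. Then $r_{\sigma'}\le r_\sigma$. For small $\eps$, the closed disc bundle $\bar D'_\rho$ of this metric lies in $\mathcal O$. The $1$-periodic orbits of $K$ have bounded length, so some non-zero multiple $\alpha$ of the $S^1$ factor contains none of them.

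Let $\Phi$ be a function with compact support in $\mathcal O$, and let $\phi^t$ be its flow. The isotopy $\phi^t\psi_t$ is generated by $\Phi+K_t\circ\phi^{-t}$. The fixed points of $\phi^1\psi_1$ are those of $\psi_1$. They lie outside $\mathcal O$, and their orbits under the two isotopies are homotopic. So there is no orbit in the class $\alpha$. Since $\Phi$ can be arbitrarily negative on $\bar D_\rho'$, this contradicts Theorem~\ref{thm:mane}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ae}]
We follow \cite[Section 4.2]{HZ} and \cite{SW}.

(1) Put $\rho=r_\sigma$. For $s>\max_{\bar D_\rho}K$, let $\kappa(s)$ be the supremum of all $c\ge0$ for which some $H\le0$, compactly supported in $S^1\times\{K<s\}$, satisfies $H\le-c$ on $S^1\times\bar D_\rho$ and $\PP_\alpha(H,\sigma)=\emptyset$. The function $\kappa$ is nondecreasing, and it is finite by Theorem~\ref{thm:mane}(1). So for almost every $s$ there is $C>0$ with $\kappa(s+\eps)\le\kappa(s)+C\eps$ for all small $\eps>0$.

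Choose $H$ as above with $c>\kappa(s)-\eps$. Choose a function $h$ which equals $-(C+2)\eps$ on $(-\infty,s]$, vanishes near $[s+\eps,\infty)$, and satisfies $0\le h'\le2(C+2)$. By the definition of $\kappa(s+\eps)$, the Hamiltonian $H+h\circ K$ has an orbit in the class $\alpha$. This orbit lies in $\{s<K<s+\eps\}$, and is a reparametrized closed orbit of $K$ of period at most $2(C+2)$. Let $\eps\to0$ and apply the Arzel\`a--Ascoli theorem. The limiting period is positive because $\alpha\ne0$.

(2) Take $\delta_0$ from Theorem~\ref{thm:small} with $\rho=1$, $R=2$, $A=0$ and any admissible $c$. For $0<\delta<\delta_0$, the argument above gives a closed orbit of the kinetic energy for $\omega_{\delta\sigma}$, in the class $\alpha$, on almost every level in $\{1<|p|<2\}$. Fibrewise scaling turns these into orbits for $\omega_\sigma$ on almost every level in $\{1/\delta<|p|<2/\delta\}$. So we may take $r_0=1/\delta_0$.
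\end{proof}

\subsection{Concluding remarks}

\subsubsection{The bound in Theorem~\ref{thm:mane} is attained}\label{ss:sharp}
For $\sigma=0$, use radial Hamiltonians of slope less than $l_\alpha$. Now let $M$ be a closed oriented hyperbolic surface with area form $\sigma$, so that $r_\sigma=1$. In Fermi coordinates around $\gamma_\alpha$, on the corresponding cyclic cover,
$$g=du^2+\cosh^2u\,dx^2,\qquad\sigma=d(\sinh u\,dx).$$
For $r\ge1$ we have $r\cosh u\ge|\sinh u+\sqrt{r^2-1}|$, with equality when $\tanh u=1/r$. It follows that $m_\alpha(r)=l_\alpha\sqrt{r^2-1}$.

A closed orbit in the class $\alpha$ on $\{|p|=r\}$, $r>1$, has constant geodesic curvature $1/r$. So it is an equidistant curve of $\gamma_\alpha$, of length $l_\alpha r/\sqrt{r^2-1}=m_\alpha'(r)$. Hence $h(|p|)$ has no orbit in the class $\alpha$ if $h'$ is supported in $(\rho,R)$ and $0\le h'<m_\alpha'$ there. We conclude that
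$$\cB(R,\rho;\sigma,\alpha)=l_\alpha\Big(\sqrt{R^2-1}-\sqrt{\rho^2-1}\Big)\qquad\text{for }1\le\rho<R.$$

\subsubsection{The conditions on $H$ in Theorem~\ref{thm:small}}\label{ss:hyp}
Take the flat torus $\T^3$ with $\sigma=dx\wedge dy$ and the atoroidal class $\alpha=(0,0,1)$. Given $\delta\ne0$ and $\rho>0$, put $\varrho=3\rho/|\delta|$ and
$$f_{s,t}(q)=q+s\varrho\,(\cos2\pi t,\ \pm\sin2\pi t,\ 0),$$
where $\pm$ is the sign of $\delta$. For the form $\delta\sigma$, the function $b_f$ is the negative constant $-\pi\rho\varrho$. So we may take $U=0$ in Proposition~\ref{prop:loop}, and then $|\partial_sp|=3\rho$. It follows that $\cB(R,\rho;\delta\sigma,\alpha)=\infty$ for all $R>4\rho$ and all $\delta\ne0$. Thus the one-sided bound on $H$ cannot be omitted.

Next let $\sigma\ne0$ be arbitrary, so that $r_\sigma>0$. Let $H$ be given by Proposition~\ref{prop:loop} with $\rho=0$, scaled by iteration so that $H\le-c$ on $S^1\times M$. For $0<\delta<1$ and $j=\lceil1/\delta\rceil$, the Hamiltonians $j\delta H(jt,q,p/\delta)$ have only contractible orbits for $\omega_{\delta\sigma}$. They are uniformly bounded and at most $-c$ on the zero section, and their supports shrink to it as $\delta\to0$. Thus $\rho=0$ cannot be allowed for any non-zero $\sigma$. This extends the hyperbolic example in \cite{Ni,Go}.

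\subsubsection{Classes which are not atoroidal}\label{ss:novex}
Let $M=\Sigma\times S^1$ with a product metric, where $\Sigma$ is a closed oriented surface of genus at least two. Let $\sigma=\eta\wedge d\theta$, where $\eta$ is a closed $1$-form on $\Sigma$ with period group $\Z$, and let $\alpha$ be the class of the $S^1$ factor. Then $\Gamma=\Z$, so $\alpha$ is not atoroidal.

The inclusion of the shortest geodesics is a homotopy equivalence $\Sigma\times S^1\to\LL$. The first homology of the infinite cyclic cover of $\Sigma$ has rank $-\chi(\Sigma)>0$ over $\Z_2[\Gamma]$. Hence $l^\sigma_\alpha=l_\alpha$, and Theorem~\ref{thm:small} applies. By contrast, on the flat torus $\T^2$ with its area form, radial Hamiltonians have only contractible orbits for every $\delta\ne0$. So there no finite threshold works.

\begin{thebibliography}{99}

\bibitem{BK} G. Benedetti and J. Kang, \emph{Relative Hofer--Zehnder capacity and positive symplectic homology}, arXiv:2010.15462.

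\bibitem{BR} G. Benedetti and A. F. Ritter, \emph{Invariance of symplectic cohomology and twisted cotangent bundles over surfaces}, arXiv:1807.02086.

\bibitem{BPS} P. Biran, L. Polterovich and D. Salamon, \emph{Propagation in Hamiltonian dynamics and relative symplectic homology}, Duke Math. J. 119 (2003), 65--118.

\bibitem{BP} L. T. Butler and G. P. Paternain, \emph{Magnetic flows on Sol-manifolds: dynamical and symplectic aspects}, arXiv:0708.1938.

\bibitem{Ch} M. Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris S\'er. I 298 (1984), 293--296.

\bibitem{CFP} K. Cieliebak, U. Frauenfelder and G. P. Paternain, \emph{Symplectic topology of Ma\~n\'e's critical values}, Geom. Topol. 14 (2010), 1765--1870.

\bibitem{Fa} M. Farber, \emph{Topology of Closed One-Forms}, Amer. Math. Soc., 2004.

\bibitem{Gi} V. L. Ginzburg, \emph{On the existence and non-existence of closed trajectories for some Hamiltonian flows}, Math. Z. 223 (1996), 397--409.

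\bibitem{Gol} C. Gol\'e, \emph{Periodic orbits for Hamiltonian systems in cotangent bundles}, Trans. Amer. Math. Soc. 343 (1994), 327--347.

\bibitem{Go} W. Gong, \emph{Symplectic deformations of Floer homology and non-contractible periodic orbits in twisted disc bundles}, arXiv:1801.08773.

\bibitem{GX} W. Gong and J. Xue, \emph{Floer homology in the cotangent bundle of a closed Finsler manifold and noncontractible periodic orbits}, arXiv:1902.00912.

\bibitem{GM} Y. Groman and W. J. Merry, \emph{The symplectic cohomology of magnetic cotangent bundles}, arXiv:1809.01085.

\bibitem{HV} H. Hofer and C. Viterbo, \emph{The Weinstein conjecture in cotangent bundles and related results}, Ann. Scuola Norm. Sup. Pisa 15 (1988), 411--445.

\bibitem{HZ} H. Hofer and E. Zehnder, \emph{Symplectic Invariants and Hamiltonian Dynamics}, Birkh\"auser, 1994.

\bibitem{LS} F. Laudenbach and J.-C. Sikorav, \emph{Hamiltonian disjunction and limits of Lagrangian submanifolds}, Internat. Math. Res. Notices (1994), 161--168.

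\bibitem{Me1} W. J. Merry, \emph{Closed orbits of a charge in a weakly exact magnetic field}, arXiv:0906.1192.

\bibitem{Me2} W. J. Merry, \emph{On the Rabinowitz Floer homology of twisted cotangent bundles}, arXiv:1002.0162.

\bibitem{Ni} C. J. Niche, \emph{Non-contractible periodic orbits of Hamiltonian flows on twisted cotangent bundles}, arXiv:math/0312074.

\bibitem{Po} L. Polterovich, \emph{An obstacle to non-Lagrangian intersections}, in: The Floer Memorial Volume, Birkh\"auser, 1995, 575--586.

\bibitem{SW} P. A. S. Salom\~ao and J. Weber, \emph{An almost existence theorem for non-contractible periodic orbits in cotangent bundles}, arXiv:1302.7282.

\bibitem{Sc} F. Schlenk, \emph{Applications of Hofer's geometry to Hamiltonian dynamics}, Comment. Math. Helv. 81 (2006), 105--121.

\bibitem{Ul} I. Uljarevi\'c, \emph{A note on somewhere positive loops of contactomorphisms}, arXiv:2601.07714.

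\bibitem{We} J. Weber, \emph{Noncontractible periodic orbits in cotangent bundles and Floer homology}, Duke Math. J. 133 (2006), 527--568.

\end{thebibliography}

\end{document}
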